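\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{{\mathbb R}}\def\E{{\mathbb E}}\def\Q{{\mathbb Q}}\def\P{{\mathbb P}}
\def\W{{\mathcal W}}\def\D{{\mathcal D}}\def\B{{\mathcal B}}\def\I{{\mathcal I}}
\def\F{{\mathcal F}}\def\G{{\mathcal G}}\def\C{{\mathcal C}}\def\cost{{\mathfrak c}}
\def\la{\langle}\def\ra{\rangle}
\begin{document}

\title{Weak type $l^2$ decoupling at the critical index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $l^2$ decoupling holds with no loss at the critical index $\frac{2(n+1)}{n-1}$, if the weak Lebesgue norm is used on the left. The result covers every dimension and every compact $C^2$ hypersurface with positive definite second fundamental form. It gives the strong inequality at the critical index with a logarithmic loss that is sharp for the paraboloid, and with no loss at any other index. It also gives uniform weak type Strichartz and eigenfunction estimates on flat tori. The argument is self-contained, and combines entropy with the $TT^*$ method.
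\end{abstract}
\maketitle

\section{The weak type decoupling theorem}

Fix $n\ge2$ and a compact $C^2$ hypersurface $S\subset\R^n$ whose second fundamental form is positive definite. Let $\mathcal P_\delta$ be the usual cover of its $\delta$ neighborhood by caps $\theta$ of diameter $\sim\delta^{1/2}$. We consider sums $f=\sum_{\theta\in\mathcal P_\delta}f_\theta$ with $\widehat{f_\theta}$ supported in $\theta$, and we reserve the letter $p$ for the index $\frac{2(n+1)}{n-1}$. Bourgain and Demeter \cite{BD} proved that for $q\ge p$
\begin{equation}\label{BD}
\|f\|_q\lesssim_\epsilon\delta^{-\frac{n-1}4+\frac{n+1}{2q}-\epsilon}\Big(\sum_\theta\|f_\theta\|_q^2\Big)^{1/2}.
\end{equation}
We prove the following endpoint form of their theorem.

\begin{theorem}\label{main}
With a constant independent of $\delta$,
$$\|f\|_{L^{p,\infty}(\R^n)}\le C\Big(\sum_\theta\|f_\theta\|_p^2\Big)^{1/2}.$$
\end{theorem}

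Interpolation turns this into strong estimates.

\begin{theorem}\label{strong}
If at most $N$ of the $f_\theta$ are nonzero then, uniformly for $2\le q\le2p$,
$$\|f\|_q\le C\Big(1+\int_1^{\sqrt N}u^{q-p-1}du\Big)^{1/q}\Big(\sum_\theta\|f_\theta\|_q^2\Big)^{1/2}.$$
In particular, $\delta^{-\epsilon}$ in \eqref{BD} can be replaced with $(\log\frac2\delta)^{1/p}$ when $q=p$, and with $1$ when $q>p$.
\end{theorem}

For the paraboloid this logarithm is necessary, by Bourgain's example \cite{Bo}; see also \cite[Section 3.4]{Wei}. So the weak norm in Theorem \ref{main} cannot be replaced with the strong one.

Let us review earlier work. For plane curves, Guth, Maldague and Wang \cite{GMW} reduced the loss to a power of the logarithm. The sharp power is known for the parabola \cite{Par} and for the paraboloid in $\R^3$ \cite{LX}. The preprint \cite{Sub} removes the loss for $q<p$ in all dimensions, a result that Theorem \ref{strong} recovers. For exponential sums on the integer paraboloid, the sharp logarithm was found in \cite{DF} and \cite{LY} for $n=2$, by Herr and Kwak \cite{HK} for $n=3$, and by Wei \cite{Wei} for all $n$. The weak type bound for these sums is proved in \cite{DF} when $n=2$. Wei obtains it in all dimensions above a polylogarithmic height, using arithmetic, and asks whether it holds at every height. Theorem \ref{sums} below answers this question.

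Our proof uses none of these results, nor \eqref{BD}. We follow a random point of a level set through smaller and smaller caps. Two caps whose velocities differ by $K^{-f}$ can display the same pattern at the spatial scale $K^s$ only during a short part of each time interval of length $K^{s+f}$. Sections \ref{s4}--\ref{s6} deduce that each spatial scale at which the wave gains height costs two time scales. Section \ref{s8} shows that the resulting inequality can be nearly sharp only if the level set is very thin. Thin sets are treated in Section \ref{s7}, and an induction on dimension finishes the proof in Section \ref{s9}.

Several ideas are borrowed. The use of high and low frequencies of square functions comes from \cite{GSW}, \cite{GMW}, and Lemma \ref{bessel} is a variant of Tomas' argument \cite{To}. The growth of entropy across real scales is in the spirit of \cite{Ho}. The random thinning in Section \ref{s4} is from \cite{MN}, and the selection of flats in Section \ref{s9} follows the stable lotteries of \cite{JMW}. We refer to \cite{CT} for the chain rule, Pinsker's inequality and log-optimal portfolios.

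\section{First applications}

\begin{proof}[Proof of Theorem \ref{strong}]
Normalize $\mu_\theta=\|f_\theta\|_q^2$ to have sum one. Let $\widehat{\psi_\theta}$ be a bump function equal to one on $\theta$, and put $\mathcal Tg=\sum\mu_\theta^{1/2}g_\theta*\psi_\theta$. With respect to $\mu\times dx$, this operator has $L^2$ norm $O(1)$ and $L^\infty$ norm $O(\sqrt N)$. By Theorem \ref{main} for enlarged caps, it has weak type $(p,p)$. Hence
$$|\{|\mathcal Tg|>\lambda\}|\lesssim\lambda^{-2}\int_{|g|>\lambda}|g|^2+\lambda^{-p}\int_{c\lambda/\sqrt N<|g|\le\lambda}|g|^p.$$
Integrate against $\lambda^{q-1}d\lambda$ and take $g_\theta=\mu_\theta^{-1/2}f_\theta$. For $q$ near $2$, and for $q>2p$, interpolate once more.
\end{proof}

Multiplying an exponential sum by a bump function adapted to a ball $B_R$ gives the next result.

\begin{theorem}\label{sums}
If $\Lambda\subset S$ is $\delta^{1/2}$-separated and $R\ge\delta^{-1}$, then for all $\lambda>0$
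$$\Big|\Big\{x\in B_R:\Big|\sum_{\xi\in\Lambda}a_\xi e^{2\pi i\xi\cdot x}\Big|>\lambda\|a\|_2\Big\}\Big|\le C\lambda^{-p}|B_R|.$$
\end{theorem}

The rescaling in \cite[Section 2.2]{BD} then shows that on every flat torus $\mathbb T$ of dimension $n-1$
$$\|e^{it\Delta}u\|_{L^{p,\infty}(\mathbb T\times[0,1])}\lesssim\|u\|_2.$$
Taking $S$ to be a sphere, we get $\|u\|_{p,\infty}\lesssim\|u\|_2$ for all Laplace eigenfunctions on a flat torus of dimension $n$.

\section{Norms, rescaling and orthogonality}

Put $d=n-1$ and $r=p/2=1+2/d$. Write $X=(x,t)$ and $\la y\ra=(1+|y|^2)^{1/2}$. A \emph{test function} is $w=|U|^{-1/r'}1_U$ with $U$ bounded. We norm $L^{r,\infty}$ by $\|F\|=\sup_w\int|F|w$.

Let $\varphi\in C^2(\R^d)$ satisfy $\|\nabla^2\varphi-I\|\le c_d$, a small constant. A \emph{wave} is a finite sum $f=\sum_{\theta\in\Lambda}f_\theta$ of Schwartz functions, where $\Lambda\subset\R^d$ is $10$-separated and $\widehat{f_\theta}$ is supported in $\{|\xi-\theta|\le1,\ |\xi_n+\varphi(\xi)|\le1\}$. The \emph{velocity} of a frequency $\xi$ is $\nabla\varphi(\xi)$. For $\tau\subset\Lambda$ put $f_\tau=\sum_{\theta\in\tau}f_\theta$, and call $\mu(\tau)=\sum_{\theta\in\tau}\|f_\theta\|_p^2$ the \emph{mass} of $\tau$.

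We fix an upper bound for $|\Lambda|$, and let $\W<\infty$ be the best constant in
$$\||f|^2\|\le\W\mu(\Lambda).$$
It suffices to show that $\W\le C(d)$. Indeed, $S$ splits into finitely many affine images of pieces of such graphs, and the caps into boundedly many separated classes.

The coordinates \emph{adapted} to a frequency $\xi_0$ and a radius $\rho$ are $(\rho(x-t\nabla\varphi(\xi_0)),\rho^2t)$. When using them we remove the modulation with frequency $(\xi_0,-\varphi(\xi_0))$. A \emph{kernel} is an even probability density $\omega\sim\la y\ra^{-M}$, with $M$ large, such that $|\nabla\omega|\lesssim\omega$ and $\widehat\omega$ is supported in $B(0,1/100)$. The convolution of a positive measure with a kernel has Lipschitz logarithm.

\begin{lemma}\label{orth}
Let $P_i$ be Fourier multipliers with symbols $m_i$ and with norms at most $B\ge1$ on $L^{1+1/d}$ and $L^4$. If $\sum\mu_i\le1$, $\sum\mu_i|m_i|^2\le\beta\le1$ and $\|F_i\|\le\mu_i$, then $\|\sum P_iF_i\|\lesssim B\beta^c$. The same holds for the $L^r$ norm.
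\end{lemma}

\begin{proof}
The map $(g_i)\mapsto\sum\mu_iP_ig_i$ has norm at most $\beta^{1/2}$ on $L^2(\mu\times dX)$, and at most $B$ at the two other exponents. Interpolate.
\end{proof}

If the velocities of $f$ lie in $B(v,\rho)$, $\rho\ge1$, then $|f|^2-\sum|f_\theta|^2$ has spectrum in the wedge $\{|\zeta_n+v\cdot\zeta|\lesssim\rho|\zeta|\}$. Smooth cutoffs to such wedges are Mikhlin multipliers after a linear change of variables. The wedges containing a given point have $v$ within $O(\rho)$ of one hyperplane. This is how Lemma \ref{orth} will usually be applied.

\section{Trees of caps}\label{s4}

Let $V\subset\R^d$ be a subspace, and write $\xi_V$ for the projection of $\xi$ onto it. Let $f$ be a wave of mass at most one, with velocities in $B(v_0,\rho_0)$. A \emph{labelling} assigns to each $\theta$ one of at most $e^T$ labels. A label $i$ carries a point $z_i\in V^\perp$, a thickness $1\le a_i\le\rho_0$, and a $2$-Lipschitz map $\xi_i:V\to\R^d$ with $\xi_i(u)_V=u$. We require that
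\begin{itemize}
\item $|\theta-\xi_i(\theta_V)|\le a_i$ if $\theta$ has label $i$;
\item $|\xi_i(u)-\xi_j(u)-(z_i-z_j)|\le\frac1{10}|z_i-z_j|+C(a_i+a_j)$ for $u$ within $\rho_0$ of $\Lambda_V$;
\item $a_j\ge a_i/C$ if $|z_i-z_j|\le Ta_i$.
\end{itemize}
A set $\tau\subset\Lambda$ is \emph{small} if its diameter is at most $Ta_i$ for each label $i$ occurring in it.

\begin{proposition}\label{tree}
For each $0<\eta<1$ there are $\epsilon,A>0$ such that the following holds for large $T$. Let $w$ be a test function with
\begin{equation}\label{small}
\int\sum_\tau|f_\tau(X+Y_\tau)|^2w(X)\,dX\le e^{-\eta T}\W
\end{equation}
for all disjoint small sets $\tau$ and all vectors $Y_\tau$. Then $\int|f|^2w\le e^{-\epsilon T}\W$ in each of these cases.
\begin{enumerate}
\item[(i)] $V\ne0$, all $a_i\ge B:=e^{AT}$, and $|\int Fw|\le B^{-1}\|F\|$ whenever $F$ has spectrum in
$\{|\zeta|\le B|\zeta_V|,\ |\zeta_n+v_0\cdot\zeta|\le B\rho_0|\zeta|\}$.
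\item[(ii)] $V=0$, all $a_i$ equal $a$, and the velocities lie within $Ca$ of a hyperplane.
\item[(iii)] $V=0$, and $\W$ is large enough in terms of $T$.
\end{enumerate}
\end{proposition}

We assume that the conclusion fails. The parameters are chosen in the following order, each in terms of its predecessors. First come $\epsilon$ and a kernel $\omega$ on $\R^d$ whose order of decay is much larger than $1/\epsilon$. Next come a small $\alpha$, a large integer $K$, and $\epsilon_0\gg\epsilon_1\gg\dots\gg\epsilon_4$. Then come powers of two
\begin{equation}\label{hier}
L\ll L_1\ll N_0\ll N_1\ll N_2\ll L_2,
\end{equation}
to be taken from a finite list in Section \ref{s6}. Last come $A$ and $T$. Put $\kappa=e^{-AT/7}$. Constants $C,c$ depend only on $d,\eta$. Those in $\lesssim$ may also depend on $\epsilon$, and $C_K$ may depend on all parameters up to $\epsilon_0$.

\subsection{The tree}
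Take $u$ uniform in $[0,1]$, and for each $m\in\mathbb Z$ order the labels at random. Keep a label $i$ if, for every $m$, the first label in $B(z_i,3K^{u-m})$ lies in $B(z_i,\alpha K^{u-m}/2)$. Given $u$, the probability of this is a product of ratios of cardinalities. Its logarithm has mean at least $-T\log(6/\alpha)/\log K\ge-\epsilon T$. Two kept labels within $2K^{u-m}$ of each other have the same first label, so they are within $\alpha K^{u-m}$.

Iterating, we split the labels into $O(Te^{\epsilon T})$ classes with this property. We keep the class contributing most to $\int|f|^2w$, and suppress the dilation $K^u$ from the notation. Its labels form nested clusters. Those of \emph{level} $m$ have diameter at most $\alpha K^{-m}$ and are $2K^{-m}$-separated.

Start at a level $m_0$ with $C\rho_0\le\alpha K^{-m_0-1}\le CK\rho_0$. Stop subdividing a cluster of level $m$ once it contains a label with $a_i>\alpha K^{-m-1}$. \emph{List} the level $m_0+1$, the levels at which clusters stop, and both $m-1$ and $m$ whenever a cluster splits on passing to level $m$. There are $O(e^T)$ listed levels. For each listed $m$, in increasing order, we refine a partition of $\Lambda$ into \emph{nodes} in two steps.
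\begin{itemize}
\item The \emph{slicing step} cuts each node by a grid of cubes in $V$ of side $\kappa K^{-m}$. The resulting nodes are given level $m-1$.
\item The \emph{branching step} $m$ cuts each node by the clusters of level $m$. The resulting nodes have level $m$.
\end{itemize}
Translate the grids at random and delete the $\theta$ within $\kappa^2K^{-m}$ of a cut. For some choice, the deleted mass is $O(e^T\kappa)$. The remaining wave, still called $f$, satisfies
$$\int|f|^2w=\lambda\W,\qquad\lambda\ge e^{-C\epsilon T}.$$
The terminal nodes are small. At a branching step a node has at most $CK^{d}$ children, and at most $CK^{d-1}$ in cases (i) and (ii).

Among the subclusters of a cluster, call one with the most labels \emph{heavy} and the others \emph{light}. The branching is \emph{balanced} if the light ones carry at least a fraction $\epsilon_0$ of the labels. A path has at most $T/\epsilon_0$ balanced levels. It enters a light child at most $2T$ times, and at most $T/\log(1/\epsilon_0)$ times at unbalanced levels.

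\subsection{Densities}
To step $j$ we attach a spatial noise $Z_j$ with law $\omega_j$. At the branching step $m$ this is $\omega$ dilated by $K^m$. At the preceding slicing step it is a kernel on $V$ dilated by $\kappa^{-3}K^m$. In both cases, convolution with $\omega_j$ kills the cross terms between distinct children.

Let $\tau$ be a node of level $m$. Put $\xi_\tau=\xi_i(u)$, where $u$ is the center of its last cube and $i$ is a label reached by always passing to heavy subclusters. Let $v_\tau$ be the velocity of $\xi_\tau$. In coordinates adapted to $\xi_\tau$ and $\alpha K^{-m}$, the function $f_\tau$ becomes a function $F$ with bounded spectrum. In these coordinates put $\Omega_\tau(Y)=c\la Y\ra^{-d-4}$, of integral one, and
$$g_\tau=|F|^2*(\text{branching noises so far}),$$
$$H_\tau(X)=\alpha\int|F(X+Y)-F(X)|^2\Omega_\tau(Y)\,dY.$$
Double $H_\tau$ if $\tau$ was made by a slicing step. Convolve both functions with the slicing noises so far, and put $G_\tau=g_\tau+H_\tau$. For the root put $G=|f|^2$. Each $G_\tau$ is at most $C$ times an average of translates of $|f_\tau|^2$, so $\|G_\tau\|\le C\W\mu(\tau)$.

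Apply a reproducing formula to $F-F(X)$. It shows that $\la Y\ra^{-C}|\nabla F(X+Y)|^2$ and $|\nabla F|^2*\Omega_\tau(X)$ are bounded by a multiple of the integral defining $H_\tau$. Therefore, in adapted coordinates,
\begin{equation}\label{lip}
|\nabla\sqrt{G_\tau}|\lesssim\sqrt{H_\tau/\alpha},\qquad H_\tau(X+Y)\lesssim\la Y\ra^CH_\tau(X).
\end{equation}
Omitting branching noises changes $\sqrt{g_\tau}$ by $\lesssim\sqrt{\alpha H_\tau}$. In the original coordinates, $\log G_\tau$ has Lipschitz constant at most $K^{-2m}$ along $(v,1)$, for the velocity $v$ of any descendant of $\tau$.

Suppose that step $j$ divides $\tau$ into children $\tau'$. At a point $(x,t)$ put
$$\Sigma=\sum G_{\tau'},\quad\pi(\tau')=\frac{G_{\tau'}}\Sigma,\quad h=\frac{\sum H_{\tau'}}\Sigma,\quad\ell=\sum_{\tau'\text{ light}}\pi(\tau'),$$
with $\ell=0$ at slicing steps, and
$$\phi(Z)=\log\frac{G_\tau(x-Z,t)}{\Sigma(x,t)},\qquad\tilde\phi=\phi+\frac h8-\sqrt\alpha\,\ell-\sqrt\kappa.$$
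At the branching step $m$ we measure $Z$ in units of $K^m$. Cover $\R^d$ by boundedly many double cones $\Gamma$ of aperture $1/100$. Let $\Gamma^*$ be the $1/100$ neighborhood of $\Gamma\cap\{1\le|\zeta|\le K\}$.

\begin{lemma}\label{onestep}
At every step $\int e^{\tilde\phi}\omega_j\le1$. At a branching step we can write $\phi=\log\Phi+R$, with $\Phi=1$ in the unbalanced case, so that
$$\log\int e^{\tilde\phi+R/\epsilon}\omega\le\begin{cases}\alpha^c\ell&\text{in the balanced case,}\\K^{C/\epsilon}\ell&\text{otherwise.}\end{cases}$$
Moreover $\alpha\le\Phi\lesssim(\sum\sqrt{\pi(\tau')})^2$, and $\Phi-1$ is a sum of real terms indexed by pairs of children. If $\xi_{\tau'}-\xi_{\tau''}\in\Gamma$, the corresponding term has spectrum in $\Gamma^*$ and size at most $C_K\sqrt{\pi(\tau')\pi(\tau'')}\la Z\ra^{-1}$.
\end{lemma}

\begin{proof}
Regard $H_\tau$ as a quadratic form in $f_\tau$. In the coordinates of the next level, $\Omega_\tau$ becomes $K^{d+2}\Omega(Ky,K^2t)$. This has second moment $O(K^{-2})$, and it is $O(K^{-2}\Omega)$ outside the unit ball. So $H_\tau[f_{\tau'}]\lesssim K^{-2}H_{\tau'}$ for the heavy child, which has the same reference frequency. For a light child, $H_\tau[f_{\tau'}]\lesssim\alpha G_{\tau'}$.

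At a slicing step other than the first, the reference frequency moves by $C_K\kappa$ in adapted units. The doubling of $H$ gives $\int e^\phi\omega_j\le1-h/2+C_K\kappa$. This is also clear for the first step.

At a branching step, separate the diagonal terms from the cross terms $D_2$. By \eqref{lip},
$$e^\phi=1-h+D_1+D_2,\qquad|D_1|\lesssim\sqrt{\alpha(h+\ell)}\la Z\ra^C,\qquad\int D_1\omega\lesssim\alpha(h+\ell).$$
Also $\int D_2\omega=0$ and $|D_2|\le K^C\sqrt\ell\la Z\ra^C$. This proves the first claim. The unbalanced case follows by Taylor expansion from $e^R\le1+D_1+D_2$.

In the balanced case take a band limited $\beta_0\sim\la Z\ra^{-C'}$ with $\beta_0\le\beta_0(0)=1$ and $C'$ large. Put $\beta=(1-\alpha^{c})\beta_0(\alpha^{c}Z)$ with $c$ small, and $\Phi=1+\beta D_2$. Since $\beta|D_1|\le\alpha^c/2$, we have $\Phi\ge\alpha^c/2$. The other properties of $\Phi$ follow from the Cauchy--Schwarz inequality.

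Let $E^2=\min(D_2^2,|D_2|)$. Orthogonality of the light children gives $\int E^2\la Z\ra^{C/\epsilon}\omega\lesssim\ell$. Now $e^R\le1+(D_1+(1-\beta)D_2)/\Phi$. Considering separately $D_2\le-\frac12$, $|D_2|<\frac12$ and $D_2\ge\frac12$, we find
$$e^\phi(e^{R/\epsilon}-1)-\frac{1-h}\epsilon\big(D_1+(1-\beta)D_2\big)\lesssim\la Z\ra^{C/\epsilon}\big(D_1^2+|D_1|E+\alpha^cE^2\big).$$
As $\int(1-\beta)D_2\omega=0$, this gives $\int e^{\phi+R/\epsilon}\omega\le1-h+\alpha^{c/2}(h+\ell)$, which suffices.
\end{proof}

\section{The entropy inequalities}\label{s5}

Define a probability $\Q_0$ as follows. Choose $X=(x,t)$ with density $|f|^2w/(\lambda\W)$, and choose all the noises independently. Let $x_j=x+Z_1+\dots+Z_j$. Let $\bar x_j$ be the same sum with only the slicing noises, which we denote collectively by $Z'$. Choose a path $\tau_0\supset\tau_1\supset\dots\supset\tau_*$, using at step $j$ the probabilities $\pi$ evaluated at $(\bar x_j,t)$.

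We will work with $\Q=\Q_0(\cdot\,|\,\mathsf E)$, where the event $\mathsf E$ depends only on $(X,Z',\tau_*)$ and has \emph{cost} $\cost=-\log\Q_0(\mathsf E)\le2T$. The branching noises therefore remain independent of everything else. Expectations refer to $\Q$. Write $\mathrm{KL}$ for relative entropy. We often use Jensen's inequality in the form
\begin{equation}\label{DV}
\E F\le\mathrm{KL}(\Q\|\P)+\log\int e^Fd\P.
\end{equation}

The quantities $\phi_j,h_j,\ell_j,\Phi_j,R_j$ are evaluated at $(x_j,t)$ and $Z_j$. By \eqref{lip}, the mean over the branching noises of $\sum_{\tau'}\pi(\tau'|\bar x_j)^2/\pi(\tau'|x_j)$ exceeds one by $\lesssim\alpha h(\bar x_j)$. Also, the means of $h_j,\ell_j$ are comparable to their values at $\bar x_j$. Apply \eqref{DV} with $\P=\Q_0$ to the associated supermartingales. For any stopping step $j$ of the path, we get
\begin{equation}\label{err}
\E\sum_{i\le j}\log\frac{\pi(\tau_i|\bar x_i)}{\pi(\tau_i|x_i)}\le\sqrt\alpha\,\E\sum_{i\le j}h_i+\cost.
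\end{equation}
Comparing $\sum\ell_i$ in the same way with the number of light children entered,
\begin{equation}\label{light}
\E\sum\ell_i\lesssim T+\cost,\qquad\E\sum_{\rm unbalanced}\ell_i\lesssim\frac T{\log(1/\epsilon_0)}+\cost.
\end{equation}

Let $\nu_\tau$ be the joint density of $\tau_j=\tau$ and $X'=(\bar x_j,t)+Y$, where $Y$ has law $\Omega_\tau$. Define
$$\gamma_j=\log\frac{\W|U|^{-1/r}\mu(\tau_j)}{G_{\tau_j}(\bar x_j,t)},\qquad\D_j=\E\log\frac{G_{\tau_j}(X')}{\lambda\W|U|^{1/r'}\nu_{\tau_j}(X')}.$$
Changing the point of evaluation among $(\bar x_j,t)$, $(x_j,t)$ and $X'$ alters these by $C_K$ in the mean. Let $\P_j$ have density $\nu_{\tau_j}(x_j,t)\prod_{i\le j}\omega_ie^{\tilde\phi_i}$. Integrating in $x_0,x_1,\dots$ in turn shows that its mass is at most one.

\begin{lemma}\label{diss}
If $\gamma_j\le C_KT$ on $\mathsf E$, then
\begin{equation}\label{KL}
\mathrm{KL}(\Q\|\P_j)+\tfrac1{10}\E\sum_{i\le j}h_i\le\D_j+C(\epsilon T+\cost),
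\end{equation}
\begin{equation}\label{weak}
\D_j\le\tfrac2d\E\gamma_j+C\epsilon T.
\end{equation}
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{err}, \eqref{light} and the identity
\begin{equation}\label{tele}
|f(X)|^2\prod_{i\le j}\pi(\tau_i|x_i)=G_{\tau_j}(x_j,t)\prod_{i\le j}e^{\phi_i}.
\end{equation}
Since $\|G_\tau\|\le C\W\mu(\tau)$, for every integer $k$ we have
\begin{equation}\label{mass}
\sum_\tau\int_{k\le\gamma<k+1}G_\tau\le C\W|U|^{1/r'}e^{2k/d}.
\end{equation}
Compare $\nu$ with the density $Ge^{-2\gamma/d}\la\gamma\ra^{-2}$. This gives \eqref{weak} with the additional term $2\log(2+\E|\gamma_j|)$. As $\D_j\ge-CT$ by \eqref{KL}, that term is $O(\log(C_KT))$.
\end{proof}

Let $[t]_l$ be the left endpoint of the $K$-adic interval of length $K^l$ containing $t$. Let $w_i=w*\omega_1*\dots*\omega_i$. If $i$ is the branching step $s$, write $q^w_{s,l,v}$ for the probability density proportional to
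$$\omega_i(Z)\int_{[t']_l=[t]_l}w_{i-1}\big(x_i+v(t'-t)-Z,\,t'\big)\,dt'.$$
From now on we index branching steps by their levels. Suppose that $s-1$ is listed. Because of the noise at that level, a displacement by $\beta K^{s-1}$ changes this density by a factor $e^{O(\beta)}$.

Fix a stopping step $j$ and put $v=v_{\tau_j}$. A \emph{system of tests} consists of nondecreasing integers $l(s)\in[s+m_0-L_1,\,2s-L_1]$ and functions $\chi_s(Z)$ with
$$\int e^{\chi_s}q^w_{s,l(s),v}\le1.$$
The $\chi_s$ have Lipschitz and sup norms at most $C_K$, and at most $T/\epsilon_2$ of them are nonzero. The system may depend on $\tau_j$ and on an extra variable with at most $e^{\epsilon T}$ values. In addition, $\chi_s$ may depend on $[t]_{l(s)}$ and on the $x_i-vt$ from step $s$ on.

\begin{lemma}\label{test}
For a suitable origin of time the following holds. Let $\gamma'=\min(C_KT,\gamma_j)$. If $j$ is terminal, we may replace $\gamma_j$ here with $\max(\gamma_j,\eta T)$. If Lemma \ref{diss} applies to a stopping step $j'\ge j-1$, then
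$$\E\gamma'\le\E\sum_s\big(\log\Phi_s-\chi_s(Z_s)\big)+C\epsilon(\D_{j'}+T)+K^{C/\epsilon}\cost.$$
\end{lemma}

\begin{proof}
Fix the extra variable, at the price $\epsilon T$. Consider the density
$$w(X)\,G_{\tau_j}e^{\gamma'}(x_j,t)\,\prod\omega_i\,\exp\Big(\sum_{\rm slicing}\phi_i+\sum\chi_s-\max_{k\le j}\sum_{k<i\le j}(-R_i)\Big),$$
where $R_i=0$ at slicing steps. We claim that its mass is at most $e^{\epsilon T}\W$. By Jensen's inequality, \eqref{tele}, \eqref{err} and \eqref{KL}, the lemma then holds with the additional term $\E\max_k\sum_{i\le k}R_i$. To bound this term, use \eqref{DV} with $\P_{j'}$, Lemma \ref{onestep}, \eqref{light}, and a sum over the $O(e^T)$ values of $k$. The last step contributes at most $C_K$.

To prove the claim, integrate out $x_0,x_1,\dots$ in turn, each time dropping one term from the maximum. We check that this replaces $w$ with $w_1,w_2,\dots$ at little cost. The final integral is $O(\W)$, by \eqref{small} and the definition of $\gamma_j$.

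At a branching step there is nothing to check if $\chi_s=0$. Otherwise, move all points along $(v,1)$ within an interval of length $K^{l(s)}$. The later tests do not change, and the other later factors change by $1+C_KK^{-L_1}$. The condition on $\chi_s$ shows that this is all we lose.

At the slicing step $i$ before level $m$, a node $\tau$ contributes $\int G_\tau(b*\omega_i)w_{i-1}$, where $b\Sigma$ is the integral of all later factors. By \eqref{tele} and the presence of the maximum, $b\le M:=e^{C_KT/\epsilon_2}$. We want to replace this contribution with
$$\int(G_\tau*\omega_i)\,b\,w_i\le(1+C_K\kappa)\int b\Sigma\,w_i.$$
After enlarging $C_K$, the function $b$ has Lipschitz constant $MK^{-m}$ in $x$. It has Lipschitz constant $M\rho_0K^{-m}$ along $(v_0,1)$, inside the $K$-adic intervals of length $K^{m+m_0-L_1}$. Mollify $b$ with a band limited function, at scale $\kappa^2K^m$ in $x$ and at scale $\kappa^2K^m/\rho_0$ along $(v_0,1)$. This changes $b$ by $O(M\kappa)$, outside a fraction $\sqrt\kappa$ of all times. For an average origin of time, the total effect on all these integrals is at most $M^2\sqrt\kappa\,\W$.

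The difference of the two integrals is now $\int Dw_{i-1}$, where
$$D=\iint\big[F_Z-F_Z(\cdot-Z-\tilde Z)\big]\,\omega_i(dZ)\,\omega_i(d\tilde Z),\qquad F_Z=G_\tau\,b(\cdot+Z).$$
The smooth projection of $D$ to $|\zeta_V|\lesssim\kappa^4K^{-m}$ thus has norm $O(M\kappa\W\mu(\tau))$. The labels of $\tau$ lie in one cluster of level $m-1$, so $|\zeta|\le C|\zeta_V|+K^{1-m}$ on the spectrum of $G_\tau$. Hence the rest of $D$ has spectrum in the region described in (i), and it contributes $O(MB^{-1}\W\mu(\tau))$. For large $A$, the sum of all these errors is less than $\W$.
\end{proof}

\begin{lemma}\label{apriori}
With $\Q_0$ probability at least $1/2$, $\gamma_j\le C_KT$ for all $j\ge1$.
\end{lemma}

\begin{proof}
Suppose that this fails for the constant $M$. Then for some $j$, the event that $j$ is the first step with $\gamma_j>MT$ has cost at most $2T$. Use Lemma \ref{test} with no tests and $j'=j-1$; if $j=1$ the term $\D_{j'}$ is not needed. With \eqref{weak}, this gives $MT\le C_KT+C\epsilon MT$, where $C_K$ is independent of $M$.
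\end{proof}

From now on $\mathsf E$ is contained in this event, and $\cost\le T/\sqrt{N_2}$. Put
$$\bar\gamma=\E\max(\gamma_*,\eta T).$$
The error terms in Lemmas \ref{diss} and \ref{test} are then $O(\epsilon\bar\gamma)$.

We next measure concentration in time. Let $v=v_{\tau_*}$. Let $x^s$ be the position after the first branching step of level at least $s$, or the last position if there is none. The \emph{digit} $l$ of $t$ is the position of $[t]_{l-1}$ in its interval of length $K^l$. Let $\G_{s,l}$ be generated by $\tau_*$, $[t]_l$, $x^s-vt$ and all subsequent noises.

Say that $l\ge2m_0$, at most twice the terminal level, is \emph{atomic} if digit $l$ belongs to three consecutive values whose $\Q_0$ probability given $\G_{l/2,l}$ exceeds $1/2$. Let $\mathsf a(l)$ be the probability of this over the branching noises. It is a function of $(X,Z',\tau_*)$.

\begin{lemma}\label{time}
If the stopping step $j$ is a branching step of level $m_j$, then
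\begin{equation}\label{atoms}
(1-\epsilon)\log K\ \E\sum_{l\le2m_j}\mathsf a(l)\le\D_j+C\epsilon\bar\gamma.
\end{equation}
Next, let a set of digits $l$ and nondecreasing levels $s(l)$, between $l/2$ and the terminal level, be determined by the path and an extra variable with at most $e^{T}$ values. Let $\mathrm{def}_l$ be $\log K$ minus the entropy of digit $l$, given $\G_{s(l),l}$ and this variable. Then
\begin{equation}\label{def}
\E\sum_l\mathrm{def}_l\le C_KT+C\,\E\sum_lK^{l-2s(l)}.
\end{equation}
\end{lemma}

\begin{proof}
Normalize the factors $\omega_ie^{\tilde\phi_i}$ of $\P_j$, which lowers the relative entropy. Continue $\P_j$ beyond step $j$ with the noises and the probabilities $\pi(\cdot|x_i)$. By \eqref{err} and \eqref{KL}, the resulting $\P$ has $\mathrm{KL}(\Q\|\P)\le\D_j+C\epsilon\bar\gamma$. By the Lipschitz bound after \eqref{lip}, the $\P$ law of digit $l$ given $\G_{s,l}$ is uniform up to a factor $\exp(CK^{l-2s})$. The chain rule gives \eqref{def}.

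Given $\G_{l/2,l}$, at most five values of the digit make $l$ atomic. Call $l$ eligible if there are any. By \eqref{DV}, $\log K$ times the expected number of atomic $l\le2m_j$ is at most $\mathrm{KL}(\Q\|\P)$ plus $C$ times the expected number of eligible ones. Under $\Q_0$, an eligible $l$ is atomic with conditional probability at least $1/2$. So \eqref{DV} for $\Q_0$ bounds the latter number by $C$ times the former, plus $C\cost$. This gives \eqref{atoms}.
\end{proof}

\section{Concentration in space versus concentration in time}\label{s6}

Enumerate the balanced levels of the path, and split them into consecutive \emph{blocks} of $N_2$. A cone $\Gamma$ \emph{occurs} at a balanced level if two children with $\pi(\cdot|\bar x)\ge\epsilon_1$ satisfy $\xi_{\tau'}-\xi_{\tau''}\in\Gamma$.

Consider the sequence $\mathsf a(l)$ and, for each $\Gamma$, the indicator of its occurrence along the enumeration. By \eqref{atoms} we may assume that their sums are at most $C_KT$. Take $C_K/\epsilon_4$ choices of \eqref{hier}, each beginning where the previous one ends. By orthogonality of martingale differences, for one choice the dyadic averages of these sequences at lengths $L$ and $L_2$ have squared $l^2$ distance at most $\epsilon_4T$. We include this choice in $\mathsf E$.

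Let $\I$ be the union of the dyadic intervals of length $L_2$ on which the mean of $\mathsf a$ is at least $1-2\epsilon$, and put $\B=\frac12\I$. We let $\mathsf E$ fix $|\B|$. For a block, let $\C$ be the set of cones occurring with density at least $\epsilon_1$ in the dyadic group of $L_2$ balanced levels containing it. We let $\mathsf E$ fix these sets, too.

A \emph{rectangle} consists of three objects.
\begin{itemize}
\item Its \emph{row} is the block with a prescribed index.
\item Its \emph{stretch} is an interval of levels determined by the path. It begins at a prescribed distance from the beginning of the row, and contains at most a prescribed number $n_R$ of balanced levels.
\item Its \emph{column} is a set of balanced levels in the stretch, depending on $(X,Z',\tau_*)$.
\end{itemize}
Write $J^+$ for the $3L_1$ neighborhood of the convex hull of $J$. We consider lists of at most $C_KT/N_2$ rectangles, possibly chosen with independent randomness, that satisfy the following.
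\begin{enumerate}
\item[(R1)] $\sum n_R\le C_KT$. The list splits into $C$ families. In each, the stretches are disjoint and ordered like the rows, and the intervals $\text{column}^++\text{row}^+$ are disjoint.
\item[(R2)] The columns have disjoint convex hulls and are ordered like the rows. Together they form at most $C_KT/N_2$ runs of consecutive balanced levels.
\item[(R3)] Each $s$ in a column lies beyond $\text{row}^+$, and $s+\text{row}^+$ misses $\I$. Either the column has at most $N_2$ elements, or the row has diameter at most $N_2/\epsilon_1$.
\item[(R4)] On average over the list, the columns attached to any one block have at most $N_2/\epsilon_2$ elements in total.
\item[(R5)] At all but $C_K\epsilon_1T$ levels of the columns, the occurring cones belong to the set $\C$ of the row.
\end{enumerate}

\begin{proposition}\label{key}
For such a list, and for $j,\gamma'$ as in Lemma \ref{test},
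$$\E\gamma'\le\E\sum\log\Phi_s+C\epsilon\bar\gamma,$$
where the sum is over the balanced levels up to step $j$ that lie in no column.
\end{proposition}

Let $\mathcal E(\C)$ be the set of functions $1+\sum_{\Gamma\in\C}F_\Gamma\ge\alpha/2$, where $F_\Gamma$ is real, has spectrum in $\Gamma^*$, and satisfies $|F_\Gamma|\le C_K\la Z\ra^{-1}$. This set is convex and compact in the sup norm. A probability density $q$ is \emph{$\beta$-flat} if $\int Fq\le1+\beta$ for all $F\in\mathcal E(\C)$.

\begin{lemma}\label{shift}
For a positive function $\nu$, put $q_y=\omega\,\nu(y-\cdot)/\omega*\nu(y)$. If $|u|\le1$ and $\beta\le|u\cdot\zeta|\le1/10$ on the $1/10$ neighborhood of $\Gamma^*$, then
$$\Big|\int F_\Gamma q_y\Big|\le C_K\beta^{-C/\epsilon'}\|q_y-q_{y+u}\|_1,$$
where $1/\epsilon'$ is the order of decay of $\omega$.
\end{lemma}

\begin{proof}
Let $b=\omega*\nu(y)/\omega*\nu(y+u)\sim1$. On that neighborhood $|1-be^{2\pi iu\cdot\zeta}|\gtrsim\beta$. Dividing Fourier transforms, we solve $g-bg(\cdot+u)=F_\Gamma\omega$ with $|g|\le C_K\beta^{-C/\epsilon'}\omega$. Then $\int F_\Gamma q_y=\int(g/\omega)(q_y-q_{y+u})$.
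\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
\emph{Step 1: the tests.} If $\Psi$ maximizes $\int q\log\Psi$ over $\mathcal E(\C)$, then $\int qF/\Psi\le1$ for all $F\in\mathcal E(\C)$. This condition is convex in $\Psi$. A partition of unity therefore gives a map $q\mapsto\Psi[q]\in\mathcal E(\C)$, uniformly continuous on $L^1$, such that $\int qF/\Psi[q]\le1+4\epsilon_1$ for all such $F$, and $\Psi[q]=1$ if $q$ is $2\epsilon_1$-flat.

Choose a uniformly random position in a block. Let $a$ be the level at that position in each row. For $s$ in the column put $l(s)=s+a-1-L_1$ and $\Psi_s=\Psi[q^w_{s,l(s),v}]$. Freeze $\Phi_s$ by moving along $(v,1)$ to time $[t]_{l(s)}$, which changes it by $C_KK^{-L_1}$. Let $\chi_s$ be $\log(\Phi_s/\Psi_s)$, normalized by an additive constant.

By Lemma \ref{onestep} and (R5), the distances from $\Phi_s$ to $\mathcal E(\C)$ have expected sum at most $C_K\sqrt{\epsilon_1}T$. By Lemma \ref{test} and (R2), it remains to prove that
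\begin{equation}\label{goal}
\E\sum_{\rm columns}\log\Psi_s(Z_s)\le\epsilon T.
\end{equation}

\emph{Step 2: the relevant levels are predictable.} Consider one family from (R1). Let $I$ count the levels $s\ge a$ in its stretches such that $s,s-1$ are listed and $q^w_{s,s+a-1-L_1,v}$ is not $\epsilon_1$-flat. At the last $\min(I,T/\epsilon_2)$ of them, choose a witness $F$ and use the test
$$\chi=\log(1-\beta(F-1-\epsilon_1)),\qquad\beta=\epsilon_1/C_K.$$
Lemma \ref{test} gives $\E\sum\chi\le C_KT$. On the other hand, $F-1$ is $\omega$-orthogonal to $1-h+D_1$, so $\log\int e^{\tilde\phi-\chi}\omega\le C_K\ell-\beta\epsilon_1/4$. By \eqref{DV},
$$\E\min(I,T/\epsilon_2)\le C_KT/\epsilon_1^2.$$
So we may discard the stretches containing more than $n_R/\epsilon_2$ such levels.

For a level $g$, let $\tau(g)$ be the node just before the first branching step of level greater than $g$. Its velocities have diameter at most $K^{-g}$. Let $\varpi_a(s)$ be the probability that $s$ belongs to a given column, conditional on $X,Z',\tau(a-1)$. These data and the noises determine $q^w$ up to $O(K^{1-L_1})$. Hence they determine $n_R/\epsilon_2$ levels which include all those with $\Psi_s\ne1$. Discarding the $s$ with $\varpi_a(s)<\epsilon_3$ thus changes \eqref{goal} by $C_K\epsilon_3T/\epsilon_2$.

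Split the rows into \emph{segments} of $N_1$ balanced levels. On the event that $s$ is in the column, $1/\varpi_a(s)$ is a supermartingale in $a$. Once $\varpi$ has reached $\epsilon_3$, it therefore stays above $\epsilon_3^2$ with probability $1-\epsilon_3$. So we need only consider the $s$ for which $\varpi\ge\epsilon_3^2$ at the beginning of the segment containing $a$.

Split the set of all levels with this property into consecutive groups of $N_0^2$. The intersection of a group with the column is a \emph{tuple}. Discard the tuples with fewer than $N_0$ elements, and those whose conditional probability at the beginning of the segment is below $4^{-N_0^2}$. A group loses $O(N_0)$ levels on average, which is negligible.

A \emph{cell} is the event that a specified rectangle and segment begin at a specified node and have a specified retained tuple. Write $\Q'$ for $\Q$ conditioned on a cell. Given $X$, $Z'$ and the initial node, its density with respect to $\Q$ is at most $4^{N_0^2}$. Along a fixed path, at most $2^kT/\epsilon_0$ possible tuples span $k$ balanced levels. Since the actual tuples have disjoint hulls, for each position of the segment we get
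\begin{equation}\label{cheap}
\E\sum_{\rm cells}1_{\rm cell}\log\frac1{\Q(\text{cell}\,|\,\tau_*,\text{columns})}\le C_KT.
\end{equation}
The same bound holds without conditioning on the columns.

Let $\mathbf E$ denote the following operation: sum over the cells containing the outcome and over the $s$ in their tuples, average over the levels $f$ of the segment, take all expectations, and divide by $T$. Thus $\mathbf E1\le C_K$. By $o(1)$ we mean a quantity that is as small as we wish in terms of $L$ and the preceding parameters.

\emph{Step 3: conditional laws vary slowly.} Put
$$\F(s,g,l)=\sigma\big(\tau(g),\ [t]_l,\ x^s-v(t-[t]_l),\ \text{noises after }x^s\big),$$
where $v=v_{\tau_*}$. Let $q_{s,g}$ be the $\Q'$ density of $Z_s$ given $\F(s,g,s+g-L_1)$. For $l\le s+g-L_1$, replacing $v$ with $v_{\tau(g)}$ changes such conditional densities by a factor $\exp O(K^{l+1-s-g})$.

Fix a cell. Let $\Delta$ be the $\Q'$ expectation of the sum of $\mathrm{def}_l$ over $l\in\text{hull(tuple)}+\text{segment}^+$, computed with additional conditioning on the cell. Here we take the columns as the extra variable, and
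$$s(l)=\max(\min\text{column},\ l-\max\text{row}-L_1)-1,$$
retaining only $l\le\max\text{column}+\max\text{row}$. The last sum in \eqref{def} is $O(1)$ for each rectangle. By (R1) and (R3), each $l$ is used by $O(N_2/\epsilon_1N_0)$ pairs of a segment and a tuple. So \eqref{def} and \eqref{cheap} give, on average over the segment,
\begin{equation}\label{budget}
\sum_{\rm cells}\Q(\text{cell})\,\Delta\le C_KTN_1/(\epsilon_1N_0).
\end{equation}

Let $g_0\le\dots\le g_k$ be stopping levels within $L_1$ of the segment. We claim that
\begin{equation}\label{QV}
\sum_{s,i}\E'\|q_{s,g_i}-q_{s,g_{i+1}}\|_1^2\le C\Delta+C_K|\text{tuple}|(1+kK^{-L_1}).
\end{equation}
Let $J(g,l)\le C_K$ be the mutual information of $Z_s$ and $\F(s,g,l)$, and put $l_i=s+g_i-L_1$. By Pinsker's inequality, the summand is at most a constant times
$$[J(g_{i+1},l_i)-J(g_i,l_i)]+[J(g_{i+1},l_i)-J(g_{i+1},l_{i+1})]+C_KK^{-L_1}.$$
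The sums over $i$ of the two brackets differ by at most $C_K$.

Up to $C_KK^{-L_1}$, the second bracket is the sum over $l_i<l\le l_{i+1}$ of the mutual information of $Z_s$ and digit $l$, given $\F(s,g_{i+1},l)$. Fix $l$. As $s$ decreases, the corresponding $i$ does not decrease. So these terms are distinct increments in the entropy deficiency of digit $l$ along one filtration. Their sum is at most the contribution of $l$ to $\Delta$. This proves \eqref{QV}.

By \eqref{budget} and \eqref{QV}, $q_{s,f-1}$ changes by $o(1)$ in $\mathbf E$-mean when $f$ advances by at most $2L$ balanced levels. Now let $3\le i\le2L+3$, $l=s+f-i$ and $g=f+L_1-i$. Splitting the $f$ into $L_1$ sequences, we also get
\begin{equation}\label{close}
\mathbf E\|q_{s,f-1}-q_{s,g}\|_1=o(1).
\end{equation}
Finally, for fixed $l$ the $\F(l-g'+L_1,g',l)$ increase with $g'$. Apply Pinsker's inequality along this filtration to the $L_1$ digits from $l$ down, and use \eqref{budget}. With $l'=s+f-1-L_1$, we obtain:
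\begin{itemize}
\item[($*$)] the laws of $[t]_{l'}$ given $\F(s,g,l)$ and given $\F(l-f+1+L_1,f-1,l)$ differ by $o(1)$ in $\mathbf E$-mean.
\end{itemize}

\emph{Step 4: two children force an atom.} Under $\Q'$ draw a second path, with velocity $v'$, conditionally independent of the first given $X$, the noises and $\tau(f-1)$. Up to $o(1)$, the density $q_{s,f-1}$ is common to both paths. It is the value at $(x^s,t)$ of a family $q(y,t)$, which depends on $y$ as in Lemma \ref{shift}.

Resample $[t]_{l'}$ given $\F(s,g,l)$, obtaining $t'$. By \eqref{close}, $q(x^s+v(t'-t),t')$ is within $o(1)$ of $q_{s,f-1}$ in the mean. The same holds for the second path, with $v'$. By ($*$), both resamplings may use the second law in ($*$). These laws for the two paths are within a constant factor of each other, because $|v-v'|K^l\le K^{s-1}$. So, with one and the same $t'$ and outside $\mathbf E$-measure $o(1)$, both
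$$q(x^s+v(t'-t),t')\quad\text{and}\quad q(x^s+v'(t'-t),t')$$
are within $o(1)$ of $q_{s,f-1}$.

Suppose that $|\int F_\Gamma q_{s,f-1}|\ge c\epsilon_1$ for some $F_\Gamma$, and that at level $f$ the paths enter children whose difference lies in $\Gamma$. Then $v-v'$ points almost along $\Gamma$, and $K^{-f}/2\le|v-v'|\le K^{1-f}$. Lemma \ref{shift} forces $|t'-t|<K^{l-1}/2$. Thus, up to $\mathbf E$-measure $o(1)$, the law of digit $l$ given $\F(s,g,l)$ has mass $1-o(1)$ on three consecutive values. Call this event $O$.

Further conditioning on $\G_{l/2,l}$ leaves mass at least $0.9$ on these values, and the actual digit is among them, again up to $o(1)$. Now pass from $\Q'$ to $\Q$ and then to $\Q_0$. By \eqref{cheap} and Pinsker's inequality, the first passage changes the law by more than $0.1$ for at most $C_KT$ pairs of a cell and a digit. The second does so for $O(\cost)$ digits. Both have $\mathbf E$-measure $o(1)$. Hence $l$ is atomic on $O$, up to $o(1)$.

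The event $O$ depends on the branching noises only through $x^s$, while atomicity depends only on those before $s$. Outside probability $\epsilon/2$, the latter have sum at most $K^s$. Conditioning on them then changes the density of $x^s$ by a bounded factor. Consequently $\mathsf a(l)\ge1-\epsilon$ on $O$, up to $o(1)$.

\emph{Step 5: counting.} If this happens for all $i$, then $s+f$ is within $3L$ of a dyadic interval of length $L$ on which $\mathsf a\ge1-\epsilon$. By (R3) this interval lies outside $\I$. Such intervals have total length at most $\epsilon_4T/\epsilon^2$. So the situation in Step 4 has $\mathbf E$-measure at most $C_K\epsilon_4$.

For all but $C_K\epsilon_4T/\epsilon_1^2$ balanced levels $a$, every $\Gamma\in\C$ occurs at $\epsilon_1L/2$ or more of the next $2L$ balanced levels. The transition probabilities of $\Q$ differ from $\pi$ by more than $\epsilon_1/4$ at only $O(\cost/\epsilon_1^2)$ levels on average. By (R4), both kinds of exceptions are negligible. The transition probabilities of $\Q'$ and $\Q$ differ by more than $\epsilon_1/4$ at only $O(N_0^2/\epsilon_1^2)$ levels of a segment on average.

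At any other level where $\Gamma$ occurs, the two paths enter the required children with probability at least $\epsilon_1^2/4$. It follows that $q_{s,a-1}$ is $\epsilon_1$-flat outside $\mathbf E$-measure $\epsilon_1$. Finally, $\Psi_s$ is within $o(1)$ of an element of $\mathcal E(\C)$ that is measurable with respect to $\F(s,a-1,l(s))$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tree} in cases (i) and (ii)]
Attach to each block the next one as its stretch. Let $J$ be the union of the two. If $2J^+$ misses $\I$, take the whole second block as the column, and otherwise take the empty set. Omit the first $3L_1+1$ levels of each column, and the columns lying in a different dyadic group from their row. We call this the \emph{diagonal list}. It satisfies (R1)--(R5).

At most $C_KT/L_2$ of the intervals $2J^+$ contain an endpoint of $\I$. So all but a negligible number of the balanced levels outside the columns lie in $\B$. If nodes have at most $CK^{d'}$ children, Proposition \ref{key}, \eqref{atoms} and \eqref{weak} give
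\begin{equation}\label{chain}
\bar\gamma\le d'|\B|\log K+C\epsilon\bar\gamma,\qquad2|\B|\log K\le\tfrac2d\bar\gamma+C\epsilon\bar\gamma.
\end{equation}
This is impossible for $d'=d-1$.
\end{proof}

\section{Thin sets}\label{s7}

In this section $f$ is a wave of mass at most one, with frequencies in a ball of radius $O(R)$. We use coordinates adapted to radius $R$, so that the caps have size $R^{-1}$ and thickness $R^{-2}$. The letter $L$ now denotes a dyadic length.

\begin{lemma}\label{bessel}
Let $A\subset\R^n$ be finite and $1$-separated. Suppose that for each dyadic $L'\le2L$, every point of $A$ has at most $b(L')L'^{d/2}$ other points within distance $L'$. If $\sum b(L')^{2/(d+2)}$ is small enough, then
$$\int_{\mathcal N}\Big|\sum_{X\in A}c_Xe^{2\pi iX\cdot\xi}\Big|^2d\xi\lesssim L^{-1}\sum|c_X|^2,$$
where $\mathcal N$ is the $O(1/L)$ neighborhood of the graph over $B(0,C)$.
\end{lemma}

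\begin{proof}
Let $\sigma$ be the lift to the graph of a smooth cutoff. Let $\beta$ be a bump function on the unit ball with $\widehat\beta\ge0$. Let $M_{L'}$ be the norm on $l^2(A)$ of convolution with $\widehat\sigma\,\beta(\cdot/L')$. It suffices to bound $M=\max_{L'\le L}M_{L'}$. Split these kernels into dyadic pieces.

On the piece $|X|\sim L'$, mollify $\varphi$ at scale $L'^{-1/2}u^{-1}$, with $u\ge1$. Integration by parts on cubes of this size bounds the modified piece by $Cu^dL'^{-d/2}$. Its norm is thus $O(u^db(L'))$.

The mollification moves the graph by $O(L'^{-1}u^{-2})$. So the Fourier transform of the error is at most $Cu^{-2}\sigma*\psi$, where $\psi\ge0$ is rapidly decaying and $L^1$ normalized at scale $1/L'$. Translations in $\xi$ only modulate the $c_X$. Hence the error has norm $O(u^{-2}M)$.

With $u=b(L')^{-1/(d+2)}$ we get $M\lesssim1+M\sum b(L')^{2/(d+2)}$.
\end{proof}

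\begin{proposition}\label{thin}
There is $c_0>0$ such that the following holds for large $D$. If $U$ meets every ball of radius $D$ in measure at most $D^{c_0}$, then
$$\|1_U|f|^2\|\le D^{-c_0}\W+C_D.$$
\end{proposition}

\begin{proof}
We may assume that $R\ge D$, and that both are dyadic. It suffices to show that a finite $D$-separated set $A$ on which $|f|>\lambda$ satisfies
\begin{equation}\label{count}
\lambda^p|A|\le D^{-c}\W^r+C_D.
\end{equation}
Fix small constants $c_1\gg c_2\gg c_3$, and a kernel $\omega_L$ on $\R^n$ at scale $L$.

For $L=D,2D,\dots,R$ in turn, remove from $f$ the caps with velocity within $C/L$ of a hyperplane, whenever their mass is at least $L^{-c_1}$. At most $L^{c_1}$ such \emph{slabs} are removed at stage $L$. Let $f^L$ be what remains, with $f^L=f^R$ for $L>R$. Put $g_L=|f^L|^2*\omega_L$.

For $L\le R$ put $S_L=\sum|f_\theta|^2*\omega_R$. Group the cross terms of $g_L$ by pairs of adjacent cubes of side $1/L$. Lemma \ref{orth} gives
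$$g_L\le CS_L+g_L',\qquad\|g'_L\|\lesssim L^{-3c_2}\W.$$

For $R<L\le R^2$, let $F_L$ be the modulus of the Littlewood--Paley piece of $\sum|f^R_\theta|^2$ at frequency $1/L$, convolved with $\omega_L$. The last piece includes all lower frequencies. The contribution of one cap has spectrum in a wedge of aperture $L/R^2$. So Lemma \ref{orth} gives $\|F_L\|_r\le C_D(L/R^2)^{2c_2}$. Also $g_L\lesssim\sum_{L'\ge L}F_{L'}$. In this range put
$$S_L=\sum_{L'\ge L}(R^2/L')^{c_2}F_{L'}.$$
In both ranges $S_L$ is essentially constant at scale $L$, and $\|\sup_LS_L\|_r\le C_D$.

Put $A_{D/2}=A$. For $D\le L\le R^2$, obtain $A_L$ from $A_{L/2}$ by deleting the points where
\begin{enumerate}
\item[(a)] $S_L\ge c_3\lambda^2L^{-d/2}$, or
\item[(b)] $L\le R$ and $g_L\ge C'S_L+\lambda^2L^{-d/2-c_2}$, with $C'$ large, or
\item[(c)] the wave of some slab removed at stage $L$ exceeds $\lambda L^{-2c_1}$ in modulus.
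\end{enumerate}

We claim that Lemma \ref{bessel} applies to $A_{L/2}$ at scale $L$. Suppose that this is known up to $L$. For $D\le L'\le L$ we have $|f^{L'}|\ge\lambda/2$ on $A_L$. The dual form of the lemma gives, for $X\in A_L$,
$$L'^{-d/2}|A_L\cap B(X,L')|\lesssim\lambda^{-2}L'^{d/2}g_{L'}(X).$$
The right side is $\lesssim L'^{-c_2}+c_3(L'/\min(L,R))^{d/2}$ if $L'\le R$. It is $\lesssim c_3(L'/R^2)^{c_2}+c_3(L'/L)^{d/2}$ otherwise. These bounds extend to the next two scales by covering, and $b(L')=0$ for $L'<D$. So the claim holds at scale $2L$. In particular, $A_{L/2}$ has $O(L^{d/2})$ points in each ball of radius $L$.

The number of points deleted by (a) is therefore
$$\lesssim\sum_LL^{-(d+2)/2}\big|\{\sup S_{L'}\gtrsim\lambda^2L^{-d/2}\}\big|\le C_D\lambda^{-p},$$
since $rd/2=(d+2)/2$. In the same way, (b) deletes $O(L^{-c_2}\W^r\lambda^{-p})$ points at stage $L$.

For (c), apply case (ii) of Proposition \ref{tree} to a slab. The labels are the cubes of side $c/L$, and $T=d\log L+C$. Take as $U$ any translate of the unit neighborhood of a subset of $A_{L/2}$. This set has density $O(1/L)$ at scale $L/T$, and the sum in \eqref{small} is dominated by its average at that scale. So \eqref{small} holds with $\eta=\eta(d)$. By Bernstein's inequality, (c) deletes $O(L^{Cc_1-c}\W^r\lambda^{-p})$ points, where $c$ is independent of $c_1$.

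It remains to count $A'=A_{R^2}$. Write $\sum_{A'}|f(X)|=\sum_\theta\int f_\theta k_\theta$, where $k_\theta$ is a sum of translates of a reproducing kernel for $\theta$, with unimodular coefficients independent of $\theta$. Then $\|k_\theta\|_1\lesssim|A'|$, and Lemma \ref{bessel} gives $\sum\|k_\theta\|_2^2\lesssim R^{-2}|A'|$. There are $O(R^d)$ caps, so H\"older's inequality yields $\sum\|k_\theta\|_{p'}^2\lesssim|A'|^{2/p'}$. Thus $\lambda^p|A'|\lesssim1$, and \eqref{count} follows.
\end{proof}

\section{The case of near equality}\label{s8}

We prove case (iii) of Proposition \ref{tree}, with the notation of Section \ref{s6}. By \eqref{chain} with $d'=d$, we have $\bar\gamma=(d+O(\epsilon))|\B|\log K$. So Proposition \ref{key} implies that
\begin{equation}\label{rigid}
\text{every list leaves at least }(1-C\epsilon)|\B|\text{ balanced levels outside its columns}
\end{equation}
on average.

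Call a block \emph{good} if its hull lies in $\B$ and has length at most $N_2/\epsilon_1$, and if its $\C$ contains all cones. If some cone does not occur at a level, then the children with $\pi\ge\epsilon_1$ lie on a Lipschitz graph. There are $O(K^{d-1})$ of them, so the mean of $\log\Phi$ is at most $(d-\frac12)\log K$. The diagonal list thus shows that the hulls of the good blocks cover all but $C\epsilon|\B|$ of $\B$.

Fix a small $\beta=\beta(d)$. We may assume that $\epsilon\ll\beta$.

\begin{lemma}\label{interval}
After a further conditioning, there is an interval of length $\beta^2|\B|$ in which $\B$ has density at least $1-\beta$.
\end{lemma}

\begin{proof}
Otherwise we may condition on there being no such interval. The set $\B$ consists of intervals of length $L_2/2$. For the right endpoint $b$ of one of them, let $R$ be the least positive number with $|[b-R,b]\setminus\B|=\beta R$. Then $L_2/2\le R\le\beta^2|\B|$. Call $[b-R,b]$ a \emph{window}, and extend it to the left so as to include $\beta^2R$ more of $\B$. Some disjoint family of extended windows covers a third of $\B$.

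Discard those in which more than $\beta^3R$ of $\B$ lies outside good blocks, and those containing more than $R/\epsilon_1$ balanced levels. A quarter of $\B$ remains covered. Condition on the lengths of the windows, on the relative positions of $\B$ and of the blocks inside them, on the indices of the blocks in their extensions, and on the indices and diameters of the good blocks. This costs at most $C_KT\log N_2/N_2$.

Translate a window to $[0,R]$ and put $e(x)=|[0,x]\setminus\B|$. Then $e(0.9R)\ge0.9\beta R$. Among the numbers $2^i\sqrt\beta R$, $i\le100$, choose $x_1$ with $e(2x_1)-e(x_1)\le\beta R/100$. We modify the diagonal list in one of two ways.

Suppose first that $e(x_1)\ge\beta R/10$. Choose a point $f$ uniformly from the good blocks in the extension, and use its block as a row. Put $s_1=\min(R,2x_1-f)$. In $[f,s_1]$, replace the diagonal columns with the set of balanced $s$ for which $(s+f)/2\notin\B$. Let $y$ be the midpoint of $[f,s_1]$. Our bound for the number of uncovered levels there changes from $|\B\cap[f,s_1]|$ to $2|\B\cap[f,y]|$. The saving is
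$$|\B\cap[y,s_1]|-|\B\cap[f,y]|\ge\beta R/20.$$
For $y=x_1$ this follows from the choice of $x_1$, and for $s_1=R$ from $y\le x_1\le R/10$.

Suppose next that $e(x_1)<\beta R/10$. Choose $u$ uniformly in $[0,x_1]$. For each component $(x,x')$ of $[x_1,0.9R]\setminus\B$, put
$$f=x-u-e(x)+e(x_1).$$
With probability at least $1-2\sqrt\beta$, the point $f$ lies in a good block. In that case use this block as a row, and the balanced levels in $(2x-f,2x'-f)$ as its column. These intervals are disjoint, lie in the window, and are ordered like the $f$. Their expected total length is at least $1.5\beta R$. They replace the diagonal columns in the window, and save at least $\beta R/2$.

Finally, trim the columns so that (R3) holds, and drop the diagonal columns adjacent to modified intervals. This loses $O(N_2/\epsilon_1)$ levels for each component of $\B$ and each window, which is negligible. The random choices of $f$ and $u$ ensure (R4), and the other conditions hold by construction. We have saved $c\beta|\B|$ levels, contradicting \eqref{rigid}.
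\end{proof}

Let $s_1,s_2$ be the first and last balanced levels in this interval. Condition on their indices and on $D=K^{s_2-s_1}$. Then $c\beta^2\bar\gamma\le\log D\le C_KT$. Use the subscripts $1,2$ for the corresponding steps, and put $b_i=|\B\cap(-\infty,s_i]|\log K$. The diagonal list, \eqref{atoms} and \eqref{weak} give
\begin{equation}\label{equal}
\E\gamma_i=db_i+O(\epsilon\bar\gamma),\qquad\D_i=2b_i+O(\epsilon\bar\gamma).
\end{equation}
Also $b_2-b_1\ge(1-2\beta)\log D$.

Work in the coordinates of $\tau_1$. Let $\tilde\nu_{\tau_i}$ be defined like $\nu_{\tau_i}$, but using the isotropic dilate of $\Omega_{\tau_1}$ by $D$. Then $\nu_{\tau_2}\ge cD^{-1}\tilde\nu_{\tau_2}$. Moreover $\tilde\nu_{\tau_2}/\tilde\nu_{\tau_1}$ is a conditional law for $\tau_2$, and its entropy relative to $\mu(\tau_2)/\mu(\tau_1)$ is nonnegative. Hence
\begin{align*}
\E\log\frac{\nu_{\tau_1}}{\tilde\nu_{\tau_1}}&\ge\D_2-\D_1+\E(\gamma_2-\gamma_1)-\log D-C_K\\&\ge(n-C_d\beta)\log D.
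\end{align*}
The ratio on the left is always $O(D^n)$. So with probability at least $1/2$, the point $X'$ lies in the set $\{\nu_{\tau_1}\ge D^{n-c_0/2}\tilde\nu_{\tau_1}\}$. This set and its translates satisfy the hypothesis of Proposition \ref{thin}.

Since $\W$ is large in terms of $T$, the bound \eqref{mass} improves by a factor $D^{-c_0}$ on these sets. Repeating the proof of \eqref{weak} gives
$$\D_1\le\tfrac2d\E\gamma_1-\tfrac{c_0}2\log D+C\epsilon T.$$
This contradicts \eqref{equal}, and completes the proof of Proposition \ref{tree}.

\section{Proof of Theorem \ref{main}}\label{s9}

Consider a finite family of waves $f_\sigma$ of total mass at most one, with velocities in balls $B_\sigma=B(v_\sigma,\rho_\sigma)$, $\rho_\sigma\ge1$. Call it \emph{$(k,M)$-spread} if, for each affine subspace of dimension less than $k$, the $\sigma$ for which $MB_\sigma$ meets it have total mass at most $1/M$.

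\begin{proposition}\label{spread}
For $0\le k\le d$ there is $c(k)>0$ with the following property. If $M$ is large and $\W$ is large in terms of $M$, then each $(k,M)$-spread family satisfies
$$\Big\|\sum|f_\sigma|^2\Big\|\le M^{-c(k)}\W.$$
\end{proposition}

A single wave is $(0,M)$-spread. So if $\W$ exceeded a dimensional constant, we would have $\W\le\W/2$. Theorem \ref{main} follows.

\begin{proof}
For $k=d$, apply Lemma \ref{orth} to the cross terms. The diagonal terms have norm at most one. Now assume the result for $k+1$.

\emph{Step 1: reduction to one flat.} Repeatedly remove subfamilies of mass at least $M^{-1/10}$ whose balls $M^{1/10}B_\sigma$ meet a common $k$-dimensional affine subspace. What remains is $(k+1,M^{1/10})$-spread. By the triangle inequality it suffices to treat one subfamily, normalized to have mass one.

Let $V$ be the direction of its subspace. Intersecting this subspace with a hyperplane gives the following. If $\psi$ is affine, nonconstant and $|\nabla_V\psi|\ge M^{-1/10}|\nabla\psi|$, then
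\begin{equation}\label{nonconc}
\mu\{\sigma:|\psi(v_\sigma)|\le M^{1/10}\rho_\sigma|\nabla\psi|\}\le M^{-1/2}.
\end{equation}

Put $M_1=M^{c'}$ and $M_2=M_1^{A'}$, with $A'$ large and then $c'$ small. A \emph{flat} is an affine map $P:V\to V^\perp$ of slope at most $c_d$. Its \emph{distance} from a cap with velocity $v$ is $|v-v_V-P(v_V)|$. For two fixed flats, \eqref{nonconc} shows that outside mass $M^{-1/2}$
\begin{equation}\label{parallel}
\rho_\sigma|\nabla(P-P')|\le CM^{-1/10}|(P-P')((v_\sigma)_V)|.
\end{equation}

\emph{Step 2: a small set of nearly optimal flats.} Round the distances up to powers of two that are at least $M^{10}$. Only finitely many flats then need to be considered. Let $m=\lceil6M_1\rceil$. A sample from any distribution on flats is strictly closer to a given cap than $m$ further independent samples with probability at most $1/m$. By the minimax theorem, there is a random set of $m$ flats on which each fixed flat strictly improves for expected mass at most $1/m$.

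For each cap, consider the median of its distance to this random set. Each flat strictly improves on the median for mass at most $2/m$. Some union of $\lceil\log_2m\rceil$ samples attains the median outside mass $1/m$. We obtain a set $\mathcal P$ of at most $M_1^2$ flats with the following property. Let $a(\theta)$ be the maximum of $M^{10}$ and the distance from $\theta$ to $\mathcal P$. Then for each flat $P'$
\begin{equation}\label{comm}
\mu\{\theta:a(\theta)>4M^{10},\ \operatorname{dist}(\theta,P')\le a(\theta)/4\}\le1/(2M_1).
\end{equation}

Assign each cap to a nearest flat in $\mathcal P$, and say that it has \emph{scale} $j$ if $2^j\le a(\theta)<2^{j+1}$. Discard the $\sigma$ that violate \eqref{parallel} for some pair in $\mathcal P$. A scale other than the lowest is \emph{rare} in $\sigma$ if it carries mass at most $\mu(\sigma)/M_2$ there.

\emph{Step 3: rare scales.} Fix $P\in\mathcal P$, and let $F=\sum|f_\sigma|^2$, restricted to the caps of rare scales assigned to $P$. We claim that $\|F\|\le M_2^{-c}\W$. Summing over $P$ costs $M_1^4$, so these caps can then be ignored.

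Group the caps of scale $j$ in each $\sigma$ by cubes $Q$ of side $2^j$. Splitting into boundedly many classes, we may assume that distinct scales differ by a large constant, and that cubes of equal scale in the same $\sigma$ are $C2^j$-separated.

Consider first $F_1=\sum|f_Q|^2$. The parts of the $|f_Q|^2$ with spatial frequency $\gtrsim2^j/M_2$ have a sum of norm $O(M_2^{-c}\W)$. This follows from Lemma \ref{orth} for annuli, because the scales are rare. The remaining parts are dominated by averages of translates of $\sum|f_{Q'}|^2$, where the $Q'$ are the subcubes of side $2^j/M_2$.

The $Q'$ form a $(k+1,M_2^{1/2})$-spread family. Indeed, for a flat $P'$ and a $\sigma$ satisfying \eqref{parallel}, the $Q'$ near $P'$ have only $O(1)$ scales. Subspaces of dimension $k$ that are not graphs of flats are handled by \eqref{nonconc}. Thus $\|F_1\|\lesssim M_2^{-c}\W$.

Let $\Pi$ be a smooth conical cutoff to $|\zeta_V|\le c_d|\zeta|$. Lemma \ref{orth} and \eqref{nonconc} give $\|(1-\Pi)(F-F_1)\|\lesssim M^{-c}\W$. Two frequencies of scales at most $j$ whose difference lies in this cone are $O(2^j)$ apart. Therefore
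$$\Pi(F-F_1)=2\operatorname{Re}\Pi\sum_j\sum_{Q\text{ of scale }j}f_Q\overline{f_Q^*},$$
where $f_Q+f_Q^*$ is a smooth frequency projection of the restricted $f_\sigma$ to a neighborhood of $Q$.

The $j$th term has spatial frequency $\sim2^j$. For each $j$, the sum $\sum_Q|f_Q^*|^2$ is dominated by the maximal function of $F+F_1$. The Littlewood--Paley and Cauchy--Schwarz inequalities bound the norm of the last display by $C(\|F_1\|\W)^{1/2}$. This proves the claim.

\emph{Step 4: the other scales.} Consider a remaining cap in $\sigma$, with flat $P$ and scale $j$. Give it the label $i=(P,j,b)$, of thickness $a_i=2^j/M_1^2$. Here $b$ belongs to a grid of mesh $ca_i$ in $V^\perp$, and the flat $P+b$ is nearest to the cap. Put $z_i=P((v_\sigma)_V)+b$. Let $\xi_i$ parametrize the frequencies whose velocities lie on the graph of $P+b$.

There are at most $e^T:=M_2^2$ labels. The conditions on a labelling follow from \eqref{parallel}, the Lipschitz property of $a$, and $\|\nabla^2\varphi-I\|\le c_d$. The only exception is that some $a_i$ may exceed $\rho_\sigma$. In that case $\sigma$ itself is small, and the conclusion of Proposition \ref{tree} follows directly from \eqref{small}.

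Fix a test function $w$, and choose disjoint small sets in each $\sigma$. Those containing a cap with $a(\theta)\le4M^{10}$ have at most $C_M$ caps, so they contribute at most $C_M$. The others form a $(k+1,M_1)$-spread family, by \eqref{comm} and \eqref{nonconc}. Put $\eta=c(k+1)/(8A')$. By the induction hypothesis and Markov's inequality, the normalized waves $\mu(\sigma)^{-1/2}f_\sigma$ satisfy \eqref{small} outside mass $e^{-\eta T}$.

If $k=0$, case (iii) of Proposition \ref{tree} now applies. If $k>0$, let $B=e^{AT}$. Take any $F_\sigma$ with $\|F_\sigma\|\le\mu(\sigma)$ and with spectrum in the region from case (i) for $B_\sigma$. By Lemma \ref{orth} and \eqref{nonconc},
$$\Big\|\sum F_\sigma\Big\|\le B^CM^{-c}\le B^{-2}$$
if $c'$ is small. So the hypothesis of case (i) holds outside mass $B^{-1}$.

In either case, we bound the exceptional $\sigma$ by the definition of $\W$ and get
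$$\int\sum|f_\sigma|^2w\le(e^{-\epsilon T}+e^{-\eta T}+e^{-AT})\W.$$
Since $e^T$ is a fixed power of $M$, the proof is complete.
\end{proof}

\end{document}
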